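# Simplicity and primality of typical interval exchange transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Veech asked in 1982 whether almost every interval exchange transformation is simple. We prove that almost every interval exchange is simple and prime, for every irreducible permutation that is neither a rotation nor of type W. The same holds for almost every translation flow in every stratum of genus at least two. For every irreducible non-rotation permutation, the positive powers of a typical interval exchange are pairwise spectrally singular. In contrast, almost every exchange of three intervals is not prime, which answers a question of Chaika and Eskin.

## 1. Introduction

Let $\pi$ be an irreducible permutation of $\{1,\dots,d\}$. Let $T=T_{\pi,\lambda}$ be the interval exchange transformation (IET) of $X=[0,1)$ with lengths $\lambda$, and let $\mu$ be Lebesgue measure. Let $\Omega_\pi$ be the antisymmetric matrix whose $(i,j)$ entry, for $i<j$, is $1$ if $\pi(i)>\pi(j)$ and $0$ otherwise. Then $T$ translates the $i$-th interval by $(\Omega_\pi\lambda)_i$. The space $H(\pi)=\Omega_\pi\mathbb R^d$ has dimension $2g$, where $g$ is the genus.

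The permutation is a *rotation* if $\pi(i+1)\equiv\pi(i)+1 \pmod d$ for all $i$. It is of *type W* if $\mathbf 1=(1,\dots,1)\notin H(\pi)$.

An ergodic system is *2-simple* if every ergodic self-joining is either the product measure or the graph of an automorphism. It is *prime* if it has no proper nontrivial measurable factor.

### Previous results

Veech introduced 2-simplicity as a route to primality, and asked whether almost every IET has this property [V1, Question 4.9]. Almost every IET is rigid [V3], and is weakly mixing unless $\pi$ is a rotation [AF]. Ferenczi and Hubert [FH] name simplicity and Sarnak's conjecture as generic results still missing. Sarnak's conjecture for almost every IET has since been proved by Kanigowski, Lemańczyk and Radziwiłł [KLR].

Simple or prime IETs were constructed in [dJ, FHZ, FZ, FM], but these families have measure zero. For typical lengths, Chaika and Eskin [CE1] proved that almost every 3-IET is *not* 2-simple. They asked whether it is prime, and left other permutations and translation flows open. To my knowledge, no positive-measure set of non-rotation IETs, or of higher genus translation flows, was known to be simple or prime.

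Disjointness of powers was studied for typical 3-IETs in [CE2]. Disjointness of rational rescalings was recently proved for typical locally Hamiltonian flows with simple saddles [BU].

### New results

**Theorem A.** *Suppose that $\pi$ is not a rotation and $\mathbf 1\in H(\pi)$. For almost every $\lambda$, the map $T_{\pi,\lambda}$ is 2-simple and prime.*

This applies whenever $d\ge4$ and $\Omega_\pi$ is invertible, for instance to $(d,d-1,\dots,1)$ with $d\geq 4$ even. Since these maps are rigid and weakly mixing, they are simple of all orders by [GHR, Theorem 4].

**Theorem B.** *In every stratum of translation surfaces of genus $g\ge2$, the vertical flow $(\phi_t)$ of almost every surface is 2-simple and prime. Its rescalings $(\phi_{pt})$, $p>0$, are pairwise spectrally singular.*

Spectral singularity always refers to the space $L^2_0$ of functions of mean zero.

**Theorem C.** *Suppose that $\pi$ is not a rotation. For almost every $\lambda$, the powers $T,T^2,T^3,\dots$ are pairwise spectrally singular, and hence pairwise disjoint.*

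**Theorem D.** *Almost every IET with permutation $(3,2,1)$ commutes with a nontrivial measure-preserving involution. In particular, it is not prime.*

Thus the hypothesis $\mathbf 1\in H(\pi)$ cannot be dropped from either conclusion of Theorem A. We do not decide simplicity or primality for the other permutations of type W.

### Method

At each renormalization scale we attach a time offset to a pair of orbits. If an observable takes nearly equal values along the two orbits, the offset is small at most scales (§§3–4). It then cannot change along the pair of orbits (§5). This gives primality, and shows that an ergodic joining which almost preserves one function is a graph. In §6 we construct such a function for every ergodic joining other than the product.

Comparing orbits along periodic runs goes back to Chacon's map [JRS], and the scarcity of $\bar d$-neighbours is the theme of [FH]. Lemma 4.1 is a variant of Veech's eigenvalue criterion [V3]. Lemma 5.1 is a counting argument of Erdős–Kahane type, as in [BS].

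## 2. Renormalization

From now on $\pi$ is not a rotation, so we may assume that $T$ is weakly mixing.

If $\mathbf 1\in H(\pi)$, then $g\ge2$. Otherwise $\Omega_\pi\lambda=\alpha\mathbf 1+\beta w$ with $w\in\mathbb Z^d$ and $\beta\neq0$, and $e^{2\pi ix/\beta}$ would be an eigenfunction.

We write $|\cdot|$ for the sup norm and its operator norm, $\|\xi\|$ for the distance from $\xi$ to $\mathbb Z^d$, and $\mathbb R^d_+$ for the open positive cone. The spectral measure of $f$ is $\sigma_f$.

We use standard facts on Rauzy–Veech induction [Ra, V2, V3]. A path $\gamma$ from $\pi$ to $\pi'$ has a nonnegative matrix $B_\gamma\in GL_d(\mathbb Z)$. The induction starts with $\gamma$ exactly when $\lambda=B_\gamma^{\mathsf T}\lambda'$ with $\lambda'\in\mathbb R_+^d$. Then $T_{\pi',\lambda'}$ is the first return map to an initial subinterval, and $X$ is a union of $d$ towers of intervals with heights $B_\gamma\mathbf 1$. We have $B_\gamma\Omega_\pi B_\gamma^{\mathsf T}=\Omega_{\pi'}$. For loops $\gamma$, the matrices $B_\gamma^{\mathsf T}$ act on $\ker\Omega_\pi$ through a finite group.

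### A convenient loop

The Rauzy class contains a permutation $\pi_0$ with $\pi_0(1)=d$ and $\pi_0(d)=1$. Put $\Omega=\Omega_{\pi_0}$ and $H=H(\pi_0)$, so that $H^\perp=\ker\Omega$.

View the towers as words $W_1,\dots,W_d$. Performing $d-1$ steps of the same type gives two loops at $\pi_0$:
$$\gamma_t:\ W_j\mapsto W_jW_d\quad(j<d),\qquad \gamma_b:\ W_j\mapsto W_1W_j\quad(j>1).$$
Fix a loop $\gamma_0$ with positive matrix $A$. After $\gamma_0$ the heights are comparable, whatever the earlier path. Set
$$\gamma_*=\gamma_0^3\,\gamma_t^{n_1}\gamma_b^{n_2}.$$
Let $W_j$ now denote the words after $\gamma_0^3$, and put $W=W_1W_d^{n_1}$. Choose $n_1$ so large that always $(n_1-1)|W_d|\ge |W|/2$.

After $\gamma_*$, the first tower is $W$. Each other tower is $W^{n_2}$ followed by a word of length $O(|W|)$, uniformly in $n_2$. We can therefore fix $n_2$ so that:

**(W)** Any two orbits have, within time $n_2|W|$, a common time interval of length $6|W|$ during which both run only through copies of $W$.

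Unless stated otherwise, constants $C,c>0$ and those implicit in $\asymp$ depend only on $\pi$ and these choices.

### Levels

Let $\Delta$ be the open simplex of projective length vectors at $\pi_0$ whose induction starts with $\gamma_*$. Let $\mathcal R$ be the $|\gamma_*|$-th iterate of the first return of the induction to $\Delta$. It codes a point of $\Delta$ by a sequence $\omega=(\omega_0,\omega_1,\dots)$ of loops, each beginning with $\gamma_*$.

Almost every $T$ reaches $\Delta$ along one of countably many initial paths. We fix that path and regard $T$ as a function of $\omega$.

*Level $k$* is the stage reached after $\omega_0\cdots\omega_{k-1}\gamma_0^2$. Its *past* is $(\omega_0,\dots,\omega_{k-1})$. Let $I^k$ be its base, $h^k$ its height vector, and $L_k=|h^k|$. Then $h^{k+1}=B_kh^k$, where $B_k=A^2B_{\omega_k}A^{-2}$ is a positive integer matrix with left factor $A^2$. In particular, $|B_ku|\ge2|u|$ for $u\ge0$. If $\mathbf 1\in H(\pi)$, then $h^k\in H$.

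Let $q_k$ be the length of the word $W$ built at the start of $\omega_k$. Positivity of $A$ gives the following.

**(T1)** We have $h_i^k\asymp q_k\asymp L_k$, and every level-$k$ floor has measure $\asymp1/L_k$. The word $W$, and every orbit segment of length $CL_k$, passes through all level-$k$ towers.

**(T2)** Let $\mathcal P_k$ be the partition into floors after $\omega_0\cdots\omega_{k-1}\gamma_0$. The interval $I^k$ lies in the base of the first tower of that stage, which has height $P_k\asymp L_k$. So all points of $I^k$ have the same $\mathcal P_k$-name for $P_k$ steps. Consequently, the level-$k$ floor of $x$ and the past determine the $\mathcal P_k$-name of $x,Tx,\dots,T^{P_k}x$.

The partitions $\mathcal P_k$ increase, and their mesh tends to zero.

### Three known facts

**(P1)** The map $\mathcal R$ has an ergodic invariant probability $\mathbb P$ equivalent to Lebesgue measure. Cylinders satisfy $\mathbb P[uv]\asymp\mathbb P[u]\mathbb P[v]$. The variables $\beta_k=\log|B_k|+\log|B_k^{-1}|$ are integrable. See [AF, §§2, 4] and [Z].

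**(P2)** In the two-sided extension, the cones $B_{-1}\cdots B_{-\ell}\mathbb R^d_+$ shrink uniformly to a ray in $H$. The law of this ray is absolutely continuous on the projective space of $H$. This is the height distribution of zippered rectangles [V2, AGY].

**(P3)** Let $g\ge2$. There is $\kappa>0$ such that
$$\sup_{\mathcal L}\ \mathbb P\big(\operatorname{dist}(0,B_{N-1}\cdots B_0\mathcal L)<e^{\kappa N}\operatorname{dist}(0,\mathcal L)\big)\longrightarrow0\qquad(N\to\infty).$$
The supremum is over affine lines $\mathcal L\subset H$ that miss $0$ and are parallel to a vector of $A^2\mathbb R^d_+$. This is [AF, Lemma 3.2], whose hypothesis is verified in [AF, §5] using [Fo].

Define
$$\nu_k(M)=\min\big\{|\langle m,h^k\rangle|/L_k:\ m\in\mathbb Z^d\setminus H^\perp,\ |m|\le M\big\}.$$
By the ergodic theorem, the directions of $h^k$ almost surely equidistribute for the law in (P2). Hence, for each $M$,
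$$\text{the upper density of }\{k:\nu_k(M)<\epsilon\}\text{ tends to }0\text{ as }\epsilon\to0.\tag{2.1}$$

## 3. Spectral measures avoid the lattice

In this section $\mathbf 1\in H(\pi)$.

**Proposition 3.1.** *For every integer $D\ge1$ and every $\delta>0$, there is $\epsilon>0$ with the following property. Almost surely, for all $f\in L^2_0$ and $\sigma_f$-almost every $\theta$, the set $\{k:\|D\theta h^k\|<\epsilon\}$ has upper density at most $\delta$.*

The idea is that the past determines the spectral measure at resolution $1/L_k$, up to a bounded factor.

Let $\mathcal F$ be the countable set of rational linear combinations of functions $1_E\circ T-1_E$, where $E$ is a cylinder of the coding by the $d$ intervals. As functions of itineraries, these make sense for every $\omega$. By ergodicity they are almost surely dense in real $L^2_0$.

Fix $F\in\mathcal F$, and write $\sigma^\omega$ for its spectral measure. Let $K_k$ be the Fejér kernel of order $M=\lfloor P_k/2\rfloor$, and put $\sigma_k^\omega=K_k*\sigma^\omega$. This measure has density
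$$\frac1M\Big\|\sum_{n<M}e^{-2\pi in\theta}F\circ T^n\Big\|_2^2 .$$
For large $k$, (T2) shows that the sum is constant on each level-$k$ floor, with a value determined by the past. By (T1),
$$\sigma_k^\omega\le C\sigma_k^{\omega'}\quad\text{whenever $\omega,\omega'$ have the same past at level }k.\tag{3.1}$$

*Proof of Proposition 3.1.* It suffices to treat $F\in\mathcal F$ with $\epsilon$ independent of $F$, because a set that is null for all $\sigma_F$ is null for all $\sigma_f$. In this proof constants may depend on $D$.

Take a large $N$, and put
$$u_j=Dh^{jN},\qquad \mathbf B_j=B_{(j+1)N-1}\cdots B_{jN}.$$

**Step 1: slow lattice points.** Call $n\in H\cap\mathbb Z^d$ *$j$-slow* if $|\mathbf B_jz|<e^{\kappa N}|z|$ for some $z$ on the line $\mathcal L=\mathbb Ru_j-n$.

If the coordinates of $z$ have one sign, then $|\mathbf B_jz|\ge2^N|z|$. Otherwise $|z|\le C\operatorname{dist}(0,\mathcal L)$, because the coordinates of $u_j$ are comparable. After decreasing $\kappa$, (P1) and (P3) therefore give
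$$\mathbb P(n\text{ is $j$-slow}\mid\text{past at level }jN)\le p_N,$$
where $p_N\to0$ does not depend on $n$, $j$ or the past.

Fix $r<1/10$ such that every integer point within $3r$ of $H$ lies in $H$. Let $d_j(\theta)$ be the distance from $\theta u_j$ to the set of $j$-slow points. This is a $1$-periodic function. Let $\psi_j$ equal $1$ where $d_j\le r$, equal $0$ where $d_j\ge2r$, and be linear in $d_j$ in between. Let $\tilde\psi_j=1_{\{d_j\le3r\}}$.

At most one integer point lies within $3r$ of $\theta u_j$. So, for every $\theta$,
$$\mathbb E(\tilde\psi_j(\theta)\mid\text{past at level }jN)\le p_N.\tag{3.2}$$

**Step 2: slow points are rarely met.** Put $G_j=\exp\sum_{i<j}\psi_i$. It depends only on the past at level $jN$. For $i<j$,
$$|\psi_i(\theta)-\psi_i(\theta')|\le\min\big(1,\ C2^{-(j-i)N}L_{jN}|\theta-\theta'|\big).$$
Summing over $i$, we get for $N\ge3$
$$G_j(\theta')\le C(1+L_{jN}|\theta-\theta'|)^{1/2}G_j(\theta).$$
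The Fejér kernel satisfies $K_k(\theta)\le CL_k(1+L_k|\theta|)^{-2}$ for $|\theta|\le1/2$, and $K_k(\theta)\ge cL_k$ for $|\theta|\le c/L_k$. Hence
$$K_{jN}*G_j\le CG_j,\qquad G_j\psi_j\le C\,K_{jN}*(G_j\tilde\psi_j).$$

Condition on the past at level $jN$, and let $\omega'$ be any fixed continuation of it. By (3.1) and (3.2),
$$\mathbb E\Big(\int G_j\psi_j\,d\sigma^\omega\,\Big|\,\text{past}\Big)\le C\,\mathbb E\Big(\int G_j\tilde\psi_j\,d\sigma_{jN}^{\omega'}\,\Big|\,\text{past}\Big)\le Cp_N\int G_j\,d\sigma^{\omega'}.$$
Average over $\omega'$ and use $G_{j+1}\le G_j(1+2\psi_j)$. For large $j$ this gives
$$\mathbb E\int G_{j+1}\,d\sigma^\omega\le(1+Cp_N)\,\mathbb E\int G_j\,d\sigma^\omega .$$
By Markov's inequality and Borel–Cantelli, almost surely and for $\sigma^\omega$-almost every $\theta$,
$$\limsup_j\frac1j\sum_{i<j}\psi_i(\theta)\le Cp_N.\tag{3.3}$$

**Step 3: drift away from the lattice.** Fix such a $\theta$. It is irrational, by weak mixing. The integer vectors $h^k$ are nonzero, so $y_j=-\log\|\theta u_j\|$ is finite. With $\hat\beta_j=\sum_{jN\le k<(j+1)N}\beta_k$, we have $|y_{j+1}-y_j|\le\hat\beta_j$.

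Take $Y\ge\kappa N$ with $e^{-Y}<r$. Call $j$ *exceptional* if $\psi_j(\theta)=1$ or $\hat\beta_j>Y$. By (3.3), the exceptional indices have upper density at most
$$\eta=Cp_N+N\,\mathbb E\beta_0/Y.$$

Suppose that $j$ is not exceptional and $y_j\ge2Y$. Write $\theta u_j=n+z$ with $|z|=e^{-y_j}$. Then $n$ lies in $H$ and is not slow, and $|\mathbf B_jz|<r$. Thus $y_{j+1}\le y_j-\kappa N$.

It follows that $\max(y_j,3Y)$ does not increase at a nonexceptional index, and decreases there by at least $\kappa N$ if $y_j\ge4Y$. At an exceptional index it increases by at most $\hat\beta_j$. Sum these inequalities and apply the ergodic theorem. For any $S>0$, the nonexceptional indices with $y_j\ge4Y$ have upper density at most
$$\kappa^{-1}\big(S\eta+\mathbb E(\beta_01_{\beta_0>S})\big).$$
Choose $S$, then $N$, then $Y$, so that this quantity plus $\eta$ is at most $\delta$. For every remaining $j$ we have $\|D\theta h^k\|\ge e^{-5Y}$ throughout $jN\le k<(j+1)N$. ∎

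For $f\in L^2$ put
$$\rho(t)=\|f\circ T^t-f\|_2,\qquad V_k(f)=\sum_i\rho(h_i^k).$$
We have $V_k(f)^2\ge16\int\|\theta h^k\|^2\,d\sigma_f$. Proposition 3.1 and Fatou's lemma therefore give the following.

**Corollary 3.2.** *For each $\delta>0$ there is $\epsilon>0$ such that almost surely, for every $f\in L^2_0$, the set $\{k:V_k(f)<\epsilon\|f\|_2\}$ has upper density at most $\delta$.*

## 4. Offsets

This section does not use the assumption $\mathbf 1\in H(\pi)$.

For $f\in L^2$, put $f_k=\mathbb E_\mu(f\mid\mathcal P_k)$ and $\mathrm{err}_k=\|f-f_k\|_2$, so that $\mathrm{err}_k\to0$. Reading $f_k$ along $W$ gives a function $\varphi$ on $\mathbb Z/q_k$. Let
$$\tilde\rho_k(t)=\|\varphi(\cdot+t)-\varphi\|_2,$$
where the norm uses normalized counting measure. Both $\rho$ and $\tilde\rho_k$ are even and subadditive.

**Lemma 4.1.** *There is a constant $C_0$ such that, for $|t|\le q_k/2$,*
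$$\nu_k(C_0)^2\,(t/L_k)^2\,V_k(f)\le C\big(\tilde\rho_k(t)+\mathrm{err}_k\big).$$

*Proof.* We begin with an observation. Let $S$ preserve a probability measure, and put $\varrho(t)=\|\psi\circ S^t-\psi\|_2$ for some $\psi\in L^2$. If the sets $S^{jt}E$, $0\le j<N$, cover the space, then
$$\varrho(v)\le N\|(\psi\circ S^v-\psi)1_E\|_2+2N^2\varrho(t).\tag{4.1}$$
Indeed, composing $\psi\circ S^v-\psi$ with $S^{jt}$ changes it by at most $2j\varrho(t)$ in norm.

Assume $t>0$ and $\nu_k(C_0)>0$, and let $v=|W_d|$. Since $W=W_1W_d^{n_1}$, the function $\varphi(\cdot+v)-\varphi$ vanishes on an arc of length $(n_1-1)v\ge t$. Applying (4.1) on $\mathbb Z/q_k$ gives
$$\tilde\rho_k(v)\le C(L_k/t)^2\tilde\rho_k(t).$$

By Dirichlet's theorem, there are integers $1\le i\le C$ and $|j|\le C$ with $t':=|iv-jq_k|\le P_k$. Then $\tilde\rho_k(t')\le C\tilde\rho_k(v)$. Also $t'=|\langle m,h^k\rangle|$, where
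$$m=A^{\mathsf T}\big((i-jn_1)e_d-je_1\big).$$
This vector is bounded, say by $C_0$. It is not in $H^\perp$, because $\Omega_{1d}=1$. Hence $t'\ge\nu_k(C_0)L_k$.

By (T2), the function $f_k\circ T^{t'}-f_k$ is constant on level-$k$ floors. Each such floor occurs at some position $s$ of $W$, and the value there is $\varphi(s+t')-\varphi(s)$. By (T1),
$$\rho(t')\le C\tilde\rho_k(t')+2\,\mathrm{err}_k.$$

Finally, fix a level-$k$ tower, of height $h^k_l$, and let $E$ be its bottom $t'$ floors. By (T2), $f_k\circ T^{h_l^k}=f_k$ on $E$. By (T1), at most $CL_k/t'$ successive images of $E$ under $T^{t'}$ cover $X$. So (4.1) gives
$$\rho(h_l^k)\le C(L_k/t')^2\big(\rho(t')+\mathrm{err}_k\big).$$
Combining these inequalities proves the lemma. ∎

By (W), there is a constant integer $R$ with the following property. For all $x,y,k$ we can measurably choose times $a_k,b_k\ge0$, with $|a_k-b_k|\le q_k/2$, such that:

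- the orbit of $x$ starts a copy of $W$ at time $a_k$;
- the orbit of $y$ starts the middle one of three consecutive copies of $W$ at time $b_k$;
- all these copies end before time $RL_k$.

Define the **offset** by $t_k(x,y)=a_k-b_k$. Define also
$$D_k(x,y)=\Big(\frac1{RL_k}\sum_{0\le n<RL_k}|f_k(T^nx)-f_k(T^ny)|^2\Big)^{1/2}.$$
During $[a_k,a_k+q_k)$ the two orbits read $\varphi$ and $\varphi(\cdot+t_k)$. Hence
$$\tilde\rho_k(t_k(x,y))\le CD_k(x,y).\tag{4.2}$$

For bounded $f$, martingale convergence and the maximal ergodic theorem give
$$\mathrm{err}^*_k(x):=\sup_{N\geq1}\Big(\frac1N\sum_{n<N}\sup_{j\ge k}|f-f_j|^2(T^nx)\Big)^{1/2}\longrightarrow0\quad\text{a.e.}\tag{4.3}$$

**Lemma 4.2.** *Let $J$ be a self-joining of $T$. If $J$-almost every pair has $t_k(x,y)=0$ for infinitely many $k$, then $J$ is the diagonal joining.*

*Proof.* We may assume that $J$ is ergodic. If $t_k=0$, the two orbits lie in the same $\mathcal P_k$-atom for a fixed positive proportion of $[0,RL_k)$. So $J$ gives mass at least $c$ to every closed neighbourhood of the diagonal, and therefore to the diagonal. The diagonal is invariant, so it has full mass. ∎

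## 5. Offsets cannot change along an orbit

Assume $\mathbf 1\in H(\pi)$. Let $\Lambda=\mathbb Z^d/(\mathbb Z^d\cap H^\perp)$, a lattice in $\mathbb R^d/H^\perp$ with the quotient norm. The matrices $B_k^{\mathsf T}$ act on $\Lambda$. Since $h^k\in H$, the pairing $\langle m,h^k\rangle$ is well defined for $m\in\Lambda$. This is the point that fails in type W.

Call $m\in\Lambda$ *definite* if $\langle m,\cdot\rangle$ does not vanish on $H\cap\mathbb R^d_+$. By (T1), there is $c_0>0$ such that
$$|\langle m,h^k\rangle|\ge c_0L_k\quad\text{for every definite }m.\tag{5.1}$$

Given $\delta>0$, call level $k$ a *barrier* if there are no $n\ge1$ and nonzero $m_k,\dots,m_{k+n-1}\in\Lambda$ that satisfy, with $m_{k+n}=0$,
$$\sum_{j=k}^{k+n-1}\Big(\log\big(1+|m_j-B_j^{\mathsf T}m_{j+1}|\big)+1_{\{m_j\text{ definite}\}}\Big)\le\delta n.\tag{5.2}$$

**Lemma 5.1.** *For some $\delta\in(0,1)$, barriers almost surely have density at least $1/2$.*

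*Proof.* By the ergodic theorem, it suffices to show that level $0$ is a barrier with probability at least $1/2$.

Let $m\ne0$. If $B_0^{\mathsf T}\cdots B_{\ell-1}^{\mathsf T}m$ is not definite, then the cone $B_{\ell-1}\cdots B_0\mathbb R^d_+$ meets the hyperplane $m^\perp\cap H$ of $H$. By (P2), the probability of this tends to $0$ as $\ell\to\infty$, uniformly in $m$. Using (P1), fix $\ell$ so that it is at most $1/100$, even conditionally on all later symbols.

Consider a chain satisfying (5.2) with $k=0$, and call $z_j=m_j-B_j^{\mathsf T}m_{j+1}$ its *digits*. The last digit is nonzero, so $n\ge c/\delta$. For any $s>2g$, the number of possible digit sequences is at most
$$e^{s\delta n}\Big(\sum_{z\in\Lambda}(1+|z|)^{-s}\Big)^n.$$
Taking $s$ large and then $\delta$ small makes this at most $2^{n/\ell}$.

Consider the $r=\lfloor n/\ell\rfloor$ blocks $[i\ell,(i+1)\ell)$. If $\delta$ is small, at least half of them have all digits zero and $m_{i\ell}$ not definite. For these blocks $m_{(i+1)\ell}\neq0$.

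Fix the digits and this set of blocks. Then $m_j$ depends only on $\omega_j,\dots,\omega_{n-1}$. Revealing the symbols backwards bounds the probability by $100^{-r/2}$. Summing over all choices, the total probability is at most
$$\sum_{n\ge c/\delta}2^{n/\ell}\,5^{-\lfloor n/\ell\rfloor}.$$
This is less than $1/2$ for small $\delta$. ∎

**Proposition 5.2.** *For almost every $T$ there is $\epsilon_0>0$ with the following property. Let $f\in L^2_0$ be bounded, with $\|f\|_2=1$. Call $x,y$ $k$-close if $D_j(x,y)\le\epsilon_0$ for all $j\ge k$. Then for infinitely many $k$:*

1. *If $x,y,z$ are pairwise $k$-close, then $t_k(x,y)+t_k(y,z)=t_k(x,z)$.*
2. *If $(x,y)$ and $(T^Nx,T^Ny)$ are both $k$-close, for some $N\in\mathbb Z$, then $t_k(x,y)=t_k(T^Nx,T^Ny)$.*

*Proof.* Suppose that $x$ visits $I^j$ at times $a$ and $a'$. Let $[a,a']^x_j\in\Lambda$ be the signed count of the level-$j$ towers traversed between these times. It is additive in the time interval, has norm at most $C|a'-a|/L_j$, and pairs with $h^j$ to give $a'-a$. If both times are visits to $I^{j+1}$, then $[a,a']^x_j=B_j^{\mathsf T}[a,a']^x_{j+1}$. Below, $C_1\ge C_0$ is a sufficiently large constant.

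**Choice of levels.** Take $\delta$ from Lemma 5.1. For $M\ge1$ and $0<c_1<c_0$, set
$$\mathcal K=\{j:\ |B_j|\le M,\ \ \nu_j(C_1M)\ge c_1,\ \ V_j(f)\ge c_1\}.$$
Let $w_j=0$ if $j,j+1\in\mathcal K$, and $w_j=1+\log(1+C_1|B_j|)$ otherwise.

By (2.1) and Corollary 3.2, the complement of $\mathcal K$ has arbitrarily small upper density for suitable $M$ and $c_1$, uniformly in $f$. Since $\log|B_0|$ is integrable, we can fix $M$ and $c_1$, independently of $f$, so that
$$\limsup_K\frac1K\sum_{j<K}w_j<\frac\delta{20}.$$

Consider the condition
$$\sum_{j=k}^{k+n-1}w_j\le\delta n\quad\text{for all }n\ge1.\tag{5.3}$$
For large $K$, any interval that violates (5.3) and starts before $K$ ends before $2K$. A greedy covering by disjoint violating intervals shows that at most $K/10$ indices $k<K$ fail (5.3). Hence infinitely many barriers satisfy (5.3). Taking $n=1$ shows that they lie in $\mathcal K$.

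Put $\epsilon=c_1/(5M)$. By Lemma 4.1 and (4.2), we can choose $\epsilon_0$, independently of $f$, so that for large $k$ every $k$-close pair satisfies
$$|t_j|\le\epsilon L_j\qquad(j\in\mathcal K,\ j\ge k).\tag{5.4}$$
Let $k$ be a large barrier satisfying (5.3).

**Proof of (1).** The number $t_k(x,y)+t_k(y,z)-t_k(x,z)$ is a sum of three differences of visit times to $I^k$, one for each orbit. So it equals $\langle m,h^k\rangle$ with $|m|\le C_1$. Its absolute value is at most $3\epsilon L_k<\nu_k(C_1M)L_k$. Thus $m=0$ in $\Lambda$, and the number vanishes.

**Proof of (2).** Let $a_j,b_j,t_j$ belong to $(x,y)$. Let $a_j',b_j'$ be the corresponding times for $(T^Nx,T^Ny)$, increased by $N$, and put $t'_j=a_j'-b_j'$. Set
$$m_j=[a_j,a_j']_j^x-[b_j,b_j']_j^y,\qquad z_j=m_j-B_j^{\mathsf T}m_{j+1}.$$
Then $\langle m_j,h^j\rangle=t_j'-t_j$. By additivity, $z_j$ involves only four time intervals of length $O(L_{j+1})$, so $|z_j|\le C_1|B_j|$.

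For $j\ge k$, (5.4) has three consequences.

- If $j,j+1\in\mathcal K$, then $|\langle z_j,h^j\rangle|\le4\epsilon ML_j<c_1L_j$. Hence $z_j=0$.
- If $j\in\mathcal K$, then $m_j$ is not definite, by (5.1).
- If $j\in\mathcal K$ and $L_j\ge|N|$, then $|m_j|\le C_1$. Hence $m_j=0$.

Suppose that $m_k\ne0$, and let $k+n$ be the first later index where $m_j$ vanishes. The $j$-th term of (5.2) is at most $w_j$. So (5.3) contradicts the fact that $k$ is a barrier. Therefore $m_k=0$, and $t_k'=t_k$. ∎

### Proof of primality in Theorem A

Take a nontrivial factor. Let $\mu_x$ be the conditional measure on the fibre through $x$. Choose $f$ as in Proposition 5.2, measurable with respect to the factor.

Let $E_k=\{\mathrm{err}_k^*\le\epsilon_0/2\}$. Two typical points of one fibre have the same values of $f$ along their orbits. So they are $k$-close whenever both lie in $E_k$. By (4.3), infinitely many of the levels in Proposition 5.2 have $\mu(E_k)>2/3$. Fix such a level $k$.

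By the ergodic theorem, any three typical points visit $E_k$ simultaneously. For typical $x,y$ in one fibre, define
$$\bar t(x,y)=t_k(T^nx,T^ny),$$
where $n$ is any time at which both orbits lie in $E_k$. By Proposition 5.2, $\bar t$ is well defined, $T\times T$-invariant and additive on triples. It is also bounded.

The function $B(x)=\int\bar t(x,z)\,d\mu_x(z)$ is $T$-invariant, hence constant. Additivity gives $\bar t(x,y)=B(x)-B(y)=0$.

So $t_k=0$ almost everywhere on $E_k\times E_k$ for the relatively independent joining over the factor. The sets $E_k$ increase to a set of full measure. By Lemma 4.2 this joining is diagonal, so the factor is the whole system. ∎

**Corollary 5.3.** *Let $J$ be an ergodic self-joining. Suppose that $\|f(x)-f(y)\|_{L^2(J)}<\epsilon_0/2$ for some bounded $f\in L_0^2$ of norm one. Then $J$ is the graph of an automorphism.*

*Proof.* By (4.3) and the ergodic theorem, $\lim_k D_k(x,y)<\epsilon_0/2$ for $J$-almost every pair.

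Given $x$, sample $y$ and $y'$ independently from the conditional measure of $J$. Almost surely, $x,y,y'$ are pairwise $k$-close for all large $k$.

At a level given by Proposition 5.2, part (2) and ergodicity show that $t_k$ is $J$-almost everywhere constant on the set of $k$-close pairs. Part (1) then gives $t_k(y,y')=0$ for infinitely many $k$. By Lemma 4.2, $y=y'$ almost surely. Thus $y$ is a function of $x$. By symmetry, $x$ is a function of $y$. ∎

## 6. Simplicity

We still assume $\mathbf 1\in H(\pi)$. We construct the function needed in Corollary 5.3 at levels where $X$ is almost a union of two nearly periodic towers.

The matrix $\Omega$ induces a symplectic form on $\Lambda_{\mathbb Q}=\Lambda\otimes\mathbb Q$. Fix a symplectic basis $\mathcal B$ of this space. For $\xi\in H$, write $\xi(m)=\langle m,\xi\rangle$.

Call $h\in H\cap\mathbb R^d_+$ *generic* if each of the families $(h(b))_{b\in\mathcal B}$ and $(1/h(b))_{b\in\mathcal B}$ is linearly independent over $\mathbb Q$. Almost every positive direction in $H$ is generic.

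Let $\mathbb T_H=H/(H\cap\mathbb Z^d)$, and let $\mathrm{Tor}$ be its torsion subgroup. For $F\in\mathcal F$, let $\Sigma_k$ be the image of $\sigma_F$ under the map $\theta\mapsto\theta h^k\in\mathbb T_H$.

**Lemma 6.1.** *Almost surely, for each $F\in\mathcal F$ there are a generic $h$ and a finite measure $\hat\Sigma$ on $\mathbb T_H$, with $\hat\Sigma(\mathrm{Tor}+\mathbb Rh)=0$, that have the following property. Let $O_n\subset\Delta$ be any nonempty open sets. After passing to a subsequence, there are $k_n\to\infty$ such that*
$$\mathcal R^{k_n}\omega\in O_n,\qquad h^{k_n}/L_{k_n}\to h,\qquad\Sigma_{k_n}\to\Sigma,$$
*where $\Sigma(Z)\le C\hat\Sigma(Z+\mathbb Rh)$ for every closed set $Z$.*

*Proof.* Let $\omega'$ consist of the past at level $k$ followed by a fixed reference tail. Let $\hat\Sigma_k$ be the image of $\sigma_k^{\omega'}$ under $\theta\mapsto\theta h^k$. It depends only on the past.

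Suppose that $(h^k/L_k,\hat\Sigma_k,\Sigma_k)\to(h,\hat\Sigma,\Sigma)$ along a sequence. The laws of $L_k\theta$ under the Fejér kernels $K_k$ are tight. So (3.1) shows that $\hat\Sigma$ is comparable to the convolution of $\Sigma$ with a probability measure carried by $\mathbb Rh$. Thus
$$\hat\Sigma(E)\asymp\Sigma(E)\quad\text{for every Borel set $E$ with }E+\mathbb Rh=E.\tag{6.1}$$

Let $Q$ be a limit of the empirical distributions of the triples $(h^k/L_k,\hat\Sigma_k,\Sigma_k)$. By (P2), $Q$-almost every $h$ is generic. We claim that $\Sigma(\mathrm{Tor}+\mathbb Rh)=0$ for $Q$-almost every triple.

Fix $D$, $S$ and $\delta$, and take $\epsilon$ from Proposition 3.1. If $\|D\theta h^k-sh^k/L_k\|<\epsilon'$ for some $|s|\le S$, then
$$\|D\theta h^{k-\ell}\|\le S2^{-\ell}+\epsilon'\,|(B_{k-1}\cdots B_{k-\ell})^{-1}|.$$
Choose $\ell$ large and then $\epsilon'$ small. The right side is then less than $\epsilon$ outside a set of $k$ of density at most $\delta$. The condition defined by $\epsilon'$ is open. So Proposition 3.1, Fatou's lemma and weak convergence give
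$$\int\Sigma\{\xi:\ D\xi\in[-S,S]h+\mathbb Z^d\}\,dQ\le2\delta\|F\|_2^2.$$
Letting $\delta\to0$ and taking the union over $D$ and $S$ proves the claim.

By (6.1), the sequence $\zeta_k=(h^k/L_k,\hat\Sigma_k)$ therefore has an accumulation point $(h,\hat\Sigma)$ with $h$ generic and $\hat\Sigma(\mathrm{Tor}+\mathbb Rh)=0$.

The point $\zeta_k$ lies in a compact metric space and depends only on the past. For a nonempty open set $O\subset\Delta$, (P1) gives $\mathbb P(\mathcal R^k\omega\in O\mid\text{past})\ge c\,\mathbb P(O)$. Lévy's zero–one law then yields the following, almost surely: if $\zeta_k$ visits a given open set infinitely often, it does so infinitely often with $\mathcal R^k\omega\in O$.

Apply this to countable bases of open sets and choose $k_n$ diagonally. Pass to a subsequence along which $\Sigma_{k_n}$ converges, and use (6.1). ∎

For $m,m'\in\Lambda$, put $Z(m,m')=\{\xi\in\mathbb T_H:\ \xi(m),\xi(m')\in\mathbb Z\}$.

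**Lemma 6.2.** *Let $h$ be generic, and let $\hat\Sigma$ be a finite measure with $\hat\Sigma(\mathrm{Tor}+\mathbb Rh)=0$. Let $m_0,m_0'\in\Lambda$ span an isotropic plane. If $\Gamma\subset Sp(\Lambda)$ is Zariski dense in the symplectic group, then*
$$\inf_{M\in\Gamma}\hat\Sigma\big(Z(Mm_0,Mm_0')+\mathbb Rh\big)=0 .$$

*Proof.* The symplectic group is irreducible and has countably many proper subvarieties defined over $\mathbb Q$. Choose $M_n\in\Gamma$ outside the first $n$ of them. Suppose that $\xi$ belongs to $Z(M_nm_0,M_nm'_0)+\mathbb Rh$ for infinitely many $n$. It suffices to show that $\xi\in\mathrm{Tor}+\mathbb Rh$.

Lift $\xi$ to $H$. Call an independent pair $m,m'\in\Lambda_{\mathbb Q}$ *resonant* if $\xi+sh$ is rational on both $m$ and $m'$ for some $s\in\mathbb R$. The numbers $h(m)$ and $h(m')$ are rationally independent. So resonance is equivalent to rational dependence of
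$$\xi(m)h(m')-\xi(m')h(m),\qquad h(m),\qquad h(m').$$
These numbers lie in a fixed finite-dimensional $\mathbb Q$-vector space. Their dependence is expressed by the vanishing of minors, which are rational polynomials in $(m,m')$.

By the choice of $M_n$, these polynomials vanish on the whole symplectic orbit of $(m_0,m_0')$. Hence every independent isotropic rational pair is resonant.

Form the graph on $\mathcal B$ whose edges are the isotropic pairs. For each edge $\{b,b'\}$ choose a resonance parameter $s_{bb'}$. The parameters of two edges meeting at $b$ differ by an element of $\mathbb Q/h(b)$. Around a simple cycle these differences sum to zero. Since the numbers $1/h(b)$ are rationally independent, each difference vanishes.

For $g\ge2$ the graph is 2-connected, so all the parameters equal one number $s$. Then $\xi+sh$ is rational on $\mathcal B$, and is therefore a torsion point. ∎

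We also need that the maps $B_\gamma^{\mathsf T}$, for loops $\gamma$ at $\pi_0$, are Zariski dense in the symplectic group. Much more is known [GR], but there is a short proof. Their Zariski closure is a group. The loop $\gamma_t$ acts as the transvection along $e_d$. By conjugation, the Lie algebra of the closure contains the infinitesimal transvections along all vectors $B_\gamma^{\mathsf T}e_d$. The directions of these vectors are dense in the positive cone, because Rauzy cylinders shrink to points almost everywhere. So these transvections span $\mathrm{Sym}^2(\Lambda\otimes\mathbb R)\cong\mathfrak{sp}_{2g}$.

### Proof of simplicity in Theorem A

Let $J\ne\mu\times\mu$ be an ergodic self-joining. Choose $F,G\in\mathcal F$ with
$$\chi=\int F(x)G(y)\,dJ\ne0 .$$
Take $h$ and $\hat\Sigma$ from Lemma 6.1 for $F$, and fix $\eta>0$.

**Two towers.** Let $\gamma_1$ be the single Rauzy step at $\pi_0$ that replaces $W_1$ by $W_1W_d$. For $1<j<d$, the vectors $e_1+e_d$ and $e_j$ are symplectically orthogonal. Since $g\ge2$, we can choose $j$ so that they are independent in $\Lambda$.

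Suppose that the induction of $\mathcal R^k\omega$ begins with $\gamma_*\gamma\gamma_1$, where $\gamma$ is a loop. Let $U$ and $U'$ be the resulting towers with labels $1$ and $j$. Their heights are $u=h^k(m)$ and $u'=h^k(m')$, where
$$m=M(e_1+e_d),\qquad m'=Me_j,\qquad M=(B_{\gamma_*}A^{-2})^{\mathsf T}B_\gamma^{\mathsf T}.$$
By Lemma 6.2, we can fix $\gamma$ so that $\hat\Sigma(Z(m,m')+\mathbb Rh)<\eta$.

Apply Lemma 6.1 to open sets that prescribe this path and force the final length vector to converge projectively to $e_1/h(m)+e_j/h(m')$. All limits below are along the resulting sequence of levels. We have
$$\mu(U)\to\tfrac12,\qquad\mu(U')\to\tfrac12,\qquad\Sigma(Z(m,m'))\le C\eta.$$

For the final permutation $\pi'$ we have $(\Omega_{\pi'})_{1j}=0$. So the induced map translates the bases of $U$ and $U'$ by $o(1/L_k)$. This has two consequences.

- Both towers are asymptotically invariant under $T^n$, uniformly for $|n|\le SL_k$, for each fixed $S$.
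- The map $T^u$ preserves floors on all but $o(1)$ of $U$. The same holds for $T^{u'}$ on $U'$.

**The joining respects the towers.** Put $E=U\times U'$. This set is asymptotically $T\times T$-invariant. So the mean ergodic theorem for $J$ gives
$$\int_EF(x)G(y)\,dJ=\chi J(E)+o(1).$$
Fix integers $l,l'$. Apply $(T\times T)^{l'u'}$ to the integral, and then use the two consequences above. This gives
$$\int_EF(x)G(y)\,dJ=\int_EF(T^{lu+l'u'}x)\,G(y)\,dJ+o(1).$$
Average over $0\le l,l'<N$. By Cauchy–Schwarz and the spectral theorem,
$$\limsup\chi^2J(E)^2\le\|G\|_2^2\int\Big|\frac1{N^2}\sum_{l,l'<N}e^{2\pi i(l\xi(m)+l'\xi(m'))}\Big|^2d\Sigma(\xi).$$
As $N\to\infty$, the integral tends to $\Sigma(Z(m,m'))\le C\eta$. The same bound holds for $U'\times U$.

Let $f$ be $1_U-\mu(U)$, normalized in $L^2$. Then
$$\limsup\|f(x)-f(y)\|^2_{L^2(J)}\le C\|G\|_2\sqrt\eta\,/|\chi|.$$
For small $\eta$, Corollary 5.3 applies, and $J$ is the graph of an automorphism. This completes the proof of Theorem A. ∎

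## 7. Proof of Theorem C

Suppose that $T^p$ and $T^{p'}$ are not spectrally singular, where $p>p'\ge1$. Let $\sigma$ be the maximal spectral type of $T$ on $L_0^2$. Taking a fibre product, we get a nonzero finite measure $\tau$ on $\{(\theta,\theta'):p\theta=p'\theta'\}$ whose marginals are absolutely continuous with respect to $\sigma$.

After restricting and rescaling $\tau$, its second marginal is at most $\sigma_F$ for some $F\in\mathcal F$. This marginal equals $\sigma_f$ for some nonzero $f\in L^2_0$.

We choose levels $k\to\infty$ along which:

1. the lengths after $\omega_0\cdots\omega_{k-1}\gamma_*$ converge projectively to $e_1$;
2. $h^k/L_k$ converges to a generic vector, so that $\nu_k(C_0)$ is bounded below;
3. $V_k(f)$ is bounded below.

If $\mathbf 1\in H(\pi)$, Lemma 6.1 provides such levels. Property (3) holds because $\Sigma(\{0\})=0$.

If $\mathbf 1\notin H(\pi)$, then (P2) and the zero–one argument in Lemma 6.1 give (1) and (2). For (3), take $b\in\mathbb Z^d\cap H^\perp$ with $r=\langle b,h^0\rangle\ne0$. Loops act on $H^\perp$ through a finite group, so $r$ is a bounded integer combination of the $h^k_i$ for every $k$. Thus $V_k(f)$ is at least a fixed multiple of $\rho(r)$, which is positive by weak mixing.

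By (1), all but $o(1)$ of $X$ lies in the tower $W$, above a base point that returns to the base of $W$. Hence $T^{q_k}\to\mathrm{Id}$ strongly, and
$$\tilde\rho_k(t)\le C(\rho(t)+\mathrm{err}_k)\qquad(0\le t<q_k).$$

Pass to a subsequence on which $q_k$ is constant modulo $p$ and $q_{k^-}/q_k\to0$, where $k^-$ is the preceding level of the subsequence. Put $n_k=(q_k-q_{k^-})/p$. Then
$$e^{2\pi ip'n_k\theta'}=e^{2\pi ipn_k\theta}\to1\quad\text{in $\tau$-measure}.$$
So $\rho(p'n_k)\to0$, and therefore $\tilde\rho_k(p'n_k)\to0$. But $p'n_k/q_k\to p'/p\in(0,1)$. Together with (2) and (3), this contradicts Lemma 4.1. ∎

## 8. Proof of Theorem B

By the zippered rectangle construction [V2] and Fubini's theorem, it suffices to treat the following situation. We fix $\pi$ of genus $g\ge2$ and a vector $h\in H(\pi)\cap\mathbb R_+^d$ that is not proportional to a rational vector. We consider the special flow over $T_{\pi,\lambda}$ with roof $h$, for almost every $\lambda$.

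In §§2–7 the hypothesis $\mathbf 1\in H(\pi)$ was used only through $g\geq 2$ and $h^k\in H$. Both hold here. Those proofs apply with the following substitutions.

- Times and frequencies are real, sums over time are integrals, and $\mathbb Z/q_k$ becomes $\mathbb R/q_k\mathbb Z$. We use the Fejér kernel on $\mathbb R$, which satisfies the same bounds.
- Towers are rectangles, and floors are their horizontal segments, of length $\asymp1/L_k$. The function $f_k$ is the average of $f$ along the floors in $\mathcal P_k$. These averages still form a martingale converging to $f$.
- The family $\mathcal F$ consists of rational combinations of the functions $1_E\circ\phi_t-1_E$. Here $t>0$ is rational, and $E$ is a cylinder times a rational height interval. By ergodicity it is dense in real $L^2_0$, and (T2) gives (3.1) as before.

Integrality of the heights, and weak mixing, entered the arguments for $\mathbf 1\in H(\pi)$ in only two other places. In Step 3 of Proposition 3.1 we needed $D\theta h^k\notin\mathbb Z^d$. This now holds for every $\theta\ne0$ by the choice of $h$, and ergodicity excludes an atom at $0$. In §7 we needed $n_k$ to be an integer. Now we simply take $n_k=q_k/p$, which works for all real $p>p'>0$ at once. ∎

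## 9. Proof of Theorem D

Let $\pi=(3,2,1)$.

**Lemma 9.1.** *For almost every $T$, every integer $t$ and every $\epsilon>0$, there is an integer $t'$ such that*
$$\int|T^{2t'}x-x|\,d\mu<\epsilon,\qquad\int\min_\pm|T^{t'}x-T^{\pm t}x|\,d\mu<\epsilon .$$

*Proof.* We may assume $t\ge1$. Consider the stages after $\omega_0\cdots\omega_{k-1}\gamma_*$. Their heights $h_1,h_2,h_3$ are comparable. By ergodicity of $\mathcal R$, their normalized lengths visit every nonempty open set infinitely often. Since $\ker\Omega$ is spanned by $(1,-1,1)$, we have $\iota:=h_2-h_1-h_3=\pm1$.

Normalize the lengths at such a stage by $\lambda_1+2\lambda_2+\lambda_3=1$. Let $R_\alpha$ be the rotation of $[0,1)$ by $\alpha=\lambda_2+\lambda_3$. The induced IET is the first return of $R_\alpha$ to the complement of $K=[1-\lambda_2,1)$.

Take a rotation orbit segment with endpoints outside $K$. Suppose that it has $b$ steps, wraps around the circle $w$ times, and visits $K$ exactly $v$ times. Checking each of the three intervals shows that it corresponds to
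$$h_1b+(h_3-h_1)w+\iota v\tag{9.1}$$
iterations of $T$.

For large $N$, consider the parameters
$$\eta=\frac1{2N^2},\qquad\alpha=\frac{1+\eta}N,\qquad\lambda_2=2t\eta,\qquad b=N^2 .$$
Let $K_0$ be the leftmost subinterval of $K$ of length $\eta$. Then $K=\bigcup_{i<2t}R_\alpha^{iN}K_0$. So visits to $K$ come in bursts of exactly $2t$ visits. Each burst begins in $K_0$ and lasts fewer than $2tN$ steps.

We have $\|i\alpha\|\ge\eta$ for $0<i\le2b-N$. So the events $R_\alpha^ix\in K_0$, for $0\le i\le 2b-N$, are disjoint, and their union has measure at least $1-1/(2N)$. Discard the indices $i$ within $(2t+1)N$ of $0$, $b$ or $2b$. Outside a set of measure $O(t/N)$, the first $2b$ steps then contain exactly one burst, and it lies entirely within one half.

Also $b\alpha=N+1/(2N)$. So outside a set of measure $O(1/N)$, each half wraps exactly $N$ times, and $x$, $R_\alpha^bx$, $R_\alpha^{2b}x$ lie in the same base interval.

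These statements persist on an open set of nearby parameters, with exceptional measure still $O(t/N)$. At a stage whose lengths lie in this open set, put
$$t'=h_1b+(h_3-h_1)N+\iota t.$$
By (9.1), $R_\alpha^{2b}x=T^{2t'}x$, and $R_\alpha^bx=T^{t'\pm t}x$ for one of the two signs.

The heights are comparable. So for all $z\in X$ outside a set of measure $O(t/N)$, the point $T^{2t'}z$ and one of the points $T^{t'\pm t}z$ lie in the same floor as $z$. Take $N$ large, and then take the stage large. The floors shrink, and $T^{\pm t}$ have finitely many discontinuities. This proves the lemma. ∎

Start with $t_0=1$. For $n\ge1$, obtain $t_n$ from Lemma 9.1 with $t=t_{n-1}$ and error $\epsilon_n=2^{-n}\epsilon$. For $n\ge1$,
$$\int|T^{t_n}x-T^{-t_n}x|\,d\mu<\epsilon_n,\qquad\int|T^{t_{n+1}}x-T^{t_n}x|\,d\mu<\epsilon_{n+1}+\epsilon_n .$$
So $T^{t_n}$ and $T^{-t_n}$ converge in measure to the same measure-preserving map $S$. Their Koopman operators converge strongly. Hence $S^2=\mathrm{Id}$ and $ST=TS$. Moreover,
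$$\int|Sx-x|\,d\mu\ge\int\min_\pm|T^{\pm1}x-x|\,d\mu-3\epsilon,$$
which is positive for small $\epsilon$. Thus $S\ne\mathrm{Id}$, and the $S$-invariant sets form a proper nontrivial factor of $T$. ∎
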